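\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb}

\def\Spec{{\rm Spec}}
\def\Der{{\rm Der}}
\def\Frac{{\rm Frac}}
\def\Aut{{\rm Aut}}
\def\Sym{{\rm Sym}}
\def\gr{{\rm gr}}
\def\bfC{{\bf C}}
\def\bfP{{\bf P}}
\def\bfQ{{\bf Q}}
\def\bfR{{\bf R}}
\def\bfZ{{\bf Z}}
\def\calO{{\mathcal O}}
\def\gta{{\mathfrak a}}
\def\gtb{{\mathfrak b}}
\def\gtc{{\mathfrak c}}
\def\gtj{{\mathfrak j}}
\def\gtm{{\mathfrak m}}
\def\gtp{{\mathfrak p}}
\def\gtq{{\mathfrak q}}
\def\ve{\varepsilon}
\def\ol{\overline}
\def\wh{\widehat}

\newtheorem{theor}{Theorem}[subsection]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theor]{Definition}
\newtheorem{rem}[theor]{Remark}

\begin{document}

\title[Local algebraicity of log canonical singularities]{Local algebraicity of log canonical singularities: the three-dimensional case}
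\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every formal or complex analytic log canonical singularity of dimension three and characteristic zero is algebraic, whether or not it is isolated. Boundary components with coefficient at least $1/2$ can be algebraized at the same time. It follows that analytic threefold flips with such boundaries are locally algebraic. The dimension is optimal: in every dimension greater than three there are terminal hypersurface singularities that are not algebraic. In dimension three the statement fails for rational singularities and for boundaries with coefficient $2/5$.
\end{abstract}

\keywords{Algebraization, log canonical, non-isolated singularities, Artin approximation}

\maketitle

\section{Introduction}

\subsection{Motivation}

\subsubsection{Historical overview}
A formal or analytic germ is called algebraic if it is isomorphic to the corresponding germ of an algebraic variety. Samuel \cite{Sam} proved that isolated hypersurface singularities are algebraic. Artin \cite[Th. 3.8]{Ar2} extended this to all isolated singularities, and Elkik \cite{El1} developed a relative theory. Whitney \cite{Whi} showed that non-isolated singularities need not be algebraic: if five smooth surfaces in $\bfC^3$ meet along a curve, then their cross-ratios along the curve can be algebraically independent.

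Some positive results for non-isolated singularities weaken the conclusion. Every analytic germ is homeomorphic to an algebraic one (Mostowski \cite{Mos}, see also \cite{FdB}), and one can algebraize in a single direction (see Gabber--Zavyalov \cite{GZ}). Other results restrict the singularities. For example, Adkins \cite{Adk} treats hypersurfaces with smooth normalization and only double normal crossings away from the origin.

\subsubsection{Singularities of the minimal model program}
The algebraicity problem is of particular interest for the singularities of birational geometry. Many theorems about them are proved by global algebraic methods, and local algebraicity appears as a hypothesis when these theorems are used on complex spaces, see for instance \cite{CGGN}.

Log canonical surface singularities and terminal threefold singularities are isolated, so Artin's theorem applies to them. Canonical, log terminal and log canonical threefolds can be singular along curves. To our knowledge it was not known whether the germs in any of these three classes are always algebraic. We show that they are, and that the answer is negative in all higher dimensions.

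\subsection{Main results}

\subsubsection{Algebraization in dimension three}
For an $\bfR$-divisor $\Delta=\sum a_iD_i$ we write $\Delta^{\ge 1/2}$ for the sum of the terms with $a_i\ge 1/2$.

\begin{theor}\label{mainth}
Let $k$ be an algebraically closed field of characteristic zero, and let $R$ be a normal complete noetherian local $k$-algebra of dimension three with residue field $k$. Let $\Delta$ be an effective $\bfR$-divisor on $\Spec(R)$, possibly zero, such that $(\Spec(R),\Delta)$ is log canonical away from the closed point.

Then there exist a normal $k$-variety $X$, a closed point $x\in X$, an $\bfR$-divisor $\Delta_X$ on $X$ and a $k$-isomorphism $\wh\calO_{X,x}\cong R$ under which $\Delta_X$ pulls back to $\Delta^{\ge 1/2}$.
\end{theor}

In particular, $R$ itself is always algebraic. The whole pair is algebraic when the boundary is reduced or has standard coefficients $1-1/m$. The pair need not be log canonical, or even $\bfR$-Gorenstein, at the closed point. This is what makes the theorem applicable to flips. The analytic versions are Theorem \ref{anth} and Corollary \ref{flipcor}.

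\subsubsection{The limits of algebraization}

\begin{theor}\label{exth}
None of the following germs over $\bfC$ is formally isomorphic to an algebraic germ:

(i) for each $n\ge 4$, a certain $n$-dimensional analytic hypersurface germ with terminal singularities;

(ii) a certain analytic log canonical pair $(\bfC^3,\frac25D)$ with $D$ reduced;

(iii) a certain normal three-dimensional formal germ with rational singularities.
\end{theor}

These examples are adaptations of Whitney's. Together, the two theorems show that log canonical singularities of dimension $n$ are all algebraic if and only if $n\le 3$. The same holds for canonical, log terminal and terminal singularities.

\begin{rem}
We do not determine the best lower bound for the coefficients; it lies between $2/5$ and $1/2$. We also do not treat semi-log canonical threefolds or positive characteristic.
\end{rem}

\subsection{Overview}

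\subsubsection{Passing to a thick curve}
In \S\ref{redsec} we show that a germ with a subscheme is algebraic as soon as a sufficiently thick infinitesimal neighborhood of the singular locus is. That such a neighborhood determines a singularity is a known principle, going back to Hironaka \cite{Hir} and Elkik \cite{El1}. See also Cutkosky--Srinivasan \cite{CS}, Temkin \cite[\S3.3]{Tem} for neighborhoods cut out by a principal ideal, and Trushin \cite{Tru} for algebraization together with a subscheme. We prove the form we need, which allows both a non-principal ideal and a subscheme.

\subsubsection{One modulus does no harm}
For a normal threefold the thick neighborhood is a non-reduced formal curve. At each of its generic points it gives a finite algebra over a field of Laurent series. Suppose that this algebra depends on at most one modulus. Then a root of the modulus can be used as a coordinate on that branch, and the algebra descends to algebraic Laurent series. Different branches require different coordinates. In \S\ref{curvesec} we combine these coordinates into one function on the thick curve and algebraize the curve by formal gluing.

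\subsubsection{The log canonical condition}
In \S\ref{lcsec} we check that a log canonical surface germ, together with the boundary components of coefficient at least $1/2$, has at most one modulus. This modulus is the $j$-invariant that occurs when a cyclic cover of the germ is simple elliptic. Theorem \ref{mainth} follows. Analytic spaces and the examples are treated in \S\ref{appsec}.

\section{Setup}

Throughout the paper $k$ is an algebraically closed field of characteristic zero.

\subsection{Formal pairs}

\subsubsection{Algebraizability}
A {\em formal pair} $(R,\gtb)$ over $k$ consists of a complete noetherian local $k$-algebra $R$ with residue field $k$ and an ideal $\gtb\subseteq R$. We allow $\gtb=R$. The pair is {\em algebraizable} if there are a $k$-scheme $X$ of finite type, a closed point $x\in X$ and a $k$-isomorphism $\wh\calO_{X,x}\cong R$ such that $\gtb$ is extended from $\calO_{X,x}$.

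A {\em presentation} of the pair consists of a ring $P=k[[x_1,\dots,x_e]]$ and ideals $I\subseteq K$ of $P$ with $R=P/I$ and $\gtb=K/I$. The maximal ideal of $P$ is denoted by $\gtm$. For a regular system of parameters $x$ of $P$, we let $k[x]^h\subset P$ be the henselization of $k[x]$ at the origin.

\begin{lem}\label{coordlem}
A pair with presentation $I\subseteq K\subseteq P$ is algebraizable if and only if $P$ has a regular system of parameters $x'$ such that $I$ and $K$ are generated by elements of $k[x']^h$.
\end{lem}
\begin{proof}
The condition is sufficient because finitely many elements of $k[x']^h$ are defined on one \'etale neighborhood of the origin.

Conversely, let $(X,x)$ be an algebraization and put $A=\calO_{X,x}^h\subseteq R$. Since $A$ is dense in $R$, there are elements $x'_i\equiv x_i$ modulo $\gtm^2$ whose images in $R$ belong to $A$. They define a morphism from an \'etale neighborhood of $x$ to affine space, and this morphism is unramified at $x$. By \cite[$\rm IV_4$, 18.4.7]{ega} the induced homomorphism $k[x']^h\to A$ is surjective. Its completion is $P\to R$. Hence its kernel generates $I$, and the preimage of $\gtb\cap A$ generates $K$.
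\end{proof}

\subsubsection{Divisors}\label{divsec}
Suppose that $R$ is normal and $\gtb$ is the ideal of a reduced divisor $D$. If $(X,x)$ algebraizes $(R,\gtb)$, then $X$ is normal at $x$. An excellent henselian local ring and its completion have the same irreducible components. So, after replacing $X$ by an \'etale neighborhood of $x$, every component of $D$ comes from $X$. Any $\bfR$-divisor supported on $D$ then comes from $X$ as well.

\subsubsection{Artin's theorems}
We use approximation in two forms. A formal solution of a system of polynomial equations over $k[x]^h$ can be approximated to any $\gtm$-adic order by a solution in $k[x]^h$ \cite[Th. 1.10]{Ar2}. A formal solution, without constant terms, of a system of complex analytic equations can be approximated to any order by a convergent solution \cite[Th. 1.2]{Ar1}.

\subsection{Fields of definition}\label{defsec}

\subsubsection{Finite pairs}
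A {\em finite pair} over a field $L$ of characteristic zero is a finite $L$-algebra $Q$ together with an ideal. It is {\em defined over} a subfield $L_0$ if it is isomorphic to the base change of a finite pair over $L_0$.

\subsubsection{The orbit closure}
Let $\ell$ and $\ell'$ be the dimensions of $Q$ and of the ideal. Choose a basis of $Q$ whose first $\ell'$ vectors span the ideal. The structure constants form an $L$-point $\zeta$ of an affine space. The connected group $G\subseteq{\rm GL}_\ell$ of matrices preserving the span of the first $\ell'$ vectors acts on this space. Two such pairs are isomorphic over $L$ exactly when their points lie in the same $G(L)$-orbit.

Let $Z(\zeta)$ be the reduced closure of the $G$-orbit of $\zeta$. The orbit is smooth, and it is open and dense in $Z(\zeta)$. Therefore, if $L_0\subseteq L$ are algebraically closed, the pair is defined over $L_0$ if and only if $Z(\zeta)$ is. Recall also that a closed subscheme of an affine space has a smallest field of definition, which does not change when $L$ is enlarged \cite[$\rm IV_2$, \S4.8]{ega}.

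\subsection{Log canonical pairs}\label{lcdefsec}
We use the standard definitions of \cite{KM} and \cite{Kol}, which apply to normal excellent $\bfQ$-schemes with a dualizing complex. A regular morphism pulls a log resolution back to a log resolution with the same discrepancies. So normality and log canonicity ascend along regular morphisms and descend along surjective ones.

\section{Reduction to a neighborhood of the singular locus}\label{redsec}

In this section we fix a presentation $I\subseteq K\subseteq P$ of a formal pair. We also fix an ideal $\gta$ with $I\subseteq\gta\subseteq\gtm$ such that both $\Spec(P/I)$ and $\Spec(P/K)$ are regular outside $V(\gta)$.

\subsection{The conductor}\label{condsec}

\subsubsection{Generators and relations}
Choose a column $f=(f_1,\dots,f_s)$ of non-zero elements of $I$ whose initial forms generate the initial ideal of $I$ in $\gr_\gtm(P)$. Choose $g=(g_1,\dots,g_{s'})$ for $K$ in the same way. Then $f$ generates $I$ and $g$ generates $K$.

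Let $A$ be a matrix whose $r$ rows generate the relations among the entries of $f$. Let $B$ be a matrix whose $r'$ rows generate the relations among the entries of the joint column $(f,g)$. Put
$$E=(P/I)^s\oplus(P/K)^{s'},\qquad E'=(P/I)^r\oplus(P/K)^{r'}.$$
Let $\Der(P)$ be the module of continuous $k$-derivations of $P$. We obtain a complex
$$\Der(P)\stackrel\delta\longrightarrow E\stackrel\rho\longrightarrow E',\qquad \delta(\theta)=(\theta f,\theta g),\quad \rho(u,v)=(Au,B(u,v)).$$
Put $W=\ker(\rho)$. Its elements correspond to pairs of $P$-linear maps $\phi\colon I\to P/I$ and $\psi\colon K\to P/K$ such that $\psi|_I$ is the reduction of $\phi$.

\begin{lem}
The module $W/{\rm im}(\delta)$ is supported on $V(\gta)$.
\end{lem}
\begin{proof}
Let $\gtq$ be a prime outside $V(\gta)$. We may assume that $I\subseteq\gtq$, since otherwise $E_\gtq=0$. There is a part $z_1,\dots,z_{a'}$ of a regular system of parameters of $P_\gtq$ such that $I_\gtq=(z_1,\dots,z_a)$ for some $a\le a'$, and either $K_\gtq=(z_1,\dots,z_{a'})$, or $K_\gtq=P_\gtq$ and $a'=a$.

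An element $(\phi,\psi)$ of $W_\gtq$ is determined by the values $\phi(z_i)$ for $i\le a$ and $\psi(z_i)$ for $i>a$. By the Jacobian criterion for power series rings in characteristic zero \cite[Th. 30.10]{Mat}, the matrix $(\partial z_i/\partial x_j)$ has rank $a'$ modulo $\gtq$. So an element of $\Der(P)_\gtq$ can be chosen with arbitrary values on the $z_i$, and $\delta_\gtq$ maps onto $W_\gtq$.
\end{proof}

\subsubsection{The constants}\label{constsec}
A power of $\gta$ annihilates $W/{\rm im}(\delta)$. By the Artin--Rees lemma there is therefore an integer $c\ge 1$ such that $W\cap\gta^nE\subseteq\delta(\gta^{n-c}\Der(P))$ for all $n\ge c$. We call $c$ a {\em conductor} and set $N=2c$. Thus
\begin{equation}\label{eq1}
W\cap\gta^NE\subseteq\delta(\gta^c\Der(P)).
\end{equation}
Now apply the Artin--Rees lemma for $\gtm$ to the submodules $\rho(\gta^NE)\subseteq\gta^NE'$ and $W\cap\gta^NE\subseteq\gta^NE$. We obtain $b\ge0$ such that for all $j\ge b$
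\begin{align}
\rho(\gta^NE)\cap\gtm^j\gta^NE'&\subseteq\rho(\gtm^{j-b}\gta^NE),\label{eq2}\\
W\cap\gtm^j\gta^NE&\subseteq\gtm^{j-b}(W\cap\gta^NE).\label{eq3}
\end{align}
Finally, fix an integer $M$ greater than $2b$ and greater than the orders of all the $f_i$ and $g_i$. None of these choices involves a coordinate system on $P$.

\subsection{Finite determinacy}

\begin{prop}\label{liftprop}
Let $f^*$ and $g^*$ be columns congruent to $f$ and $g$ modulo $\gtm^M\gta^N$. Suppose that there are matrices $A^*$ and $B^*$, congruent to $A$ and $B$ modulo $\gtm^M$, with $A^*f^*=0$ and $B^*(f^*,g^*)=0$. Then some $k$-automorphism of $P$ takes the ideal $(f^*)$ onto $I$ and the ideal $(g^*)$ onto $K$.
\end{prop}
\begin{proof}
Choose coordinates $x$ on $P$ and use them to identify $\Der(P)$ with $P^e$. For $\xi\in\gtm P^e$ let $\ve(\xi)\in E$ be the class of $(f^*(x+\xi),g^*(x+\xi))$.

{\it Step 1. Successive approximation.} We construct $\xi_j\in\gtm^{M-b}\gta^cP^e$ for $j\ge M$ such that
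$$\ve(\xi_j)\in\gtm^j\gta^NE,\qquad \xi_{j+1}-\xi_j\in\gtm^{j-b}P^e.$$
We start with $\xi_M=0$. Suppose that $\xi_j$ is given and write $\ve=\ve(\xi_j)$.

The matrices $A^*(x+\xi_j)$ and $B^*(x+\xi_j)$ define a map $E\to E'$ that kills $\ve$, and they are congruent to $A$ and $B$ modulo $\gtm^{M-b}$. Hence $\rho(\ve)\in\gtm^{j+M-b}\gta^NE'$. By (\ref{eq2}) we have $\rho(\ve)=\rho(\ve')$ for some
$$\ve'\in\gtm^{j+M-2b}\gta^NE\subseteq\gtm^{j+1}\gta^NE.$$
Then $\ve-\ve'\in W\cap\gtm^j\gta^NE$. By (\ref{eq3}) and (\ref{eq1}), $\ve-\ve'=\delta(\eta)$ with $\eta\in\gtm^{j-b}\gta^cP^e$. Put $\xi_{j+1}=\xi_j-\eta$.

The first derivatives of $f^*-f$ and $g^*-g$ belong to $\gtm^M\gta^{N-1}\subseteq\gtm^M\gta^c$. Therefore the Jacobian matrix of $(f^*,g^*)$ at $x+\xi_j$ is congruent to the Jacobian matrix of $(f,g)$ at $x$ modulo $\gtm^{M-b}\gta^c$. Taylor's formula gives
$$\ve(\xi_{j+1})\in\ve-\delta(\eta)+\left(\gtm^{M-b}\gta^c+\gtm^{j-b}\gta^c\right)\gtm^{j-b}\gta^cE.$$
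Here $\ve-\delta(\eta)=\ve'$, and we have $j\ge M>2b$ and $N=2c$. So $\ve(\xi_{j+1})\in\gtm^{j+1}\gta^NE$, as required.

{\it Step 2. Comparison of lengths.} The limit $\xi$ of the $\xi_j$ belongs to $\gtm^2P^e$ and satisfies $\ve(\xi)=0$. So $x\mapsto x+\xi$ defines an automorphism $\sigma$ of $P$ with $\sigma(f^*)\subseteq I$ and $\sigma(g^*)\subseteq K$.

The entries of $f^*$ and $f$ have the same initial forms, so the initial ideal of $(f^*)$ contains that of $I$. For every $j$, the colength of $(f^*)+\gtm^j$ is therefore at most the colength of $I+\gtm^j$. Combined with the inclusion just proved, this gives $\sigma(f^*)+\gtm^j=I+\gtm^j$ for all $j$. Hence $\sigma(f^*)=I$. The same argument gives $\sigma(g^*)=K$.
\end{proof}

\subsection{Algebraization}

\begin{theor}\label{redth}
Let $N$ be as in \S\ref{constsec}. If the pair presented by $I+\gta^N\subseteq K+\gta^N$ is algebraizable, then so is the pair presented by $I\subseteq K$.
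\end{theor}
\begin{proof}
By Lemma \ref{coordlem} there are coordinates $x$ on $P$ and columns $u,v$ over $k[x]^h$ that generate $I+\gta^N$ and $K+\gta^N$, respectively. Write $f=\beta u$ and $g=\gamma v$ with matrices $\beta,\gamma$ over $P$. The entries of $A,B,\beta,\gamma$ form a solution of the polynomial system
$$A\beta u=0,\qquad B(\beta u,\gamma v)=0,$$
whose coefficients belong to $k[x]^h$. Let $A',B',\beta',\gamma'$ be a solution over $k[x]^h$ that agrees with this one modulo $\gtm^M$. Put $f'=\beta'u$ and $g'=\gamma'v$.

The entries of $f'-f$ belong to $\gtm^M(I+\gta^N)$, and those of $g'-g$ belong to $\gtm^M(K+\gta^N)$. So there are square matrices $U,V$ over $P$, congruent to the identity modulo $\gtm^M$, such that $f'\equiv Uf$ and $g'\equiv Vg$ modulo $\gtm^M\gta^N$. Proposition \ref{liftprop} applies to
$$f^*=U^{-1}f',\quad g^*=V^{-1}g',\quad A^*=A'U,\quad B^*=B'\,{\rm diag}(U,V).$$
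We obtain an automorphism of $P$ taking $(f')$ onto $I$ and $(g')$ onto $K$. The entries of $f'$ and $g'$ belong to $k[x]^h$, so Lemma \ref{coordlem} finishes the proof.
\end{proof}

\begin{rem}\label{isorem}
If $\gta=\gtm$, then the thick pair is finite over $k$ and the hypothesis holds automatically. This recovers the known algebraizability of pairs with isolated singularities. In particular, it applies to a normal surface germ with a reduced divisor.
\end{rem}

\section{One-dimensional singular loci}\label{curvesec}

\subsection{Transversal pairs}

\subsubsection{Coefficient fields}
Let $(R,\gtb)$ be a formal pair. Let $\gta\subset R$ be a radical ideal with $\dim(R/\gta)=1$ such that $\Spec(R)$ and $\Spec(R/\gtb)$ are regular outside $V(\gta)$. Denote the minimal primes of $\gta$ by $\gtp_1,\dots,\gtp_m$, and fix an element $x$ of the maximal ideal of $R$ that lies in none of them.

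Let $\gtp$ be one of the $\gtp_i$ and put $\kappa=\Frac(R/\gtp)$. This is a finite extension of $k((x))$, so it is a field of Laurent series over $k$. Each ring $R_\gtp/\gtp^nR_\gtp$ is a finite local $k((x))$-algebra with residue field $\kappa$. By Hensel's lemma it contains a unique copy of $\kappa$ over $k((x))$, and we regard it as a $\kappa$-algebra in this way.

\subsubsection{Counting moduli}
Fix an algebraic closure $\ol\kappa$ of $\kappa$ and set
$$T_\gtp=\varprojlim_n\,(R_\gtp/\gtp^nR_\gtp)\otimes_\kappa\ol\kappa.$$
We call $(T_\gtp,\gtb T_\gtp)$ the {\em transversal pair} at $\gtp$. It is a formal pair over $\ol\kappa$.

The homomorphism $R_\gtp\to T_\gtp$ is flat and local, and its closed fiber is the separable field extension $\ol\kappa/\kappa$. Thus it is formally smooth. Since $R_\gtp$ is excellent, it is regular by Andr\'e's theorem \cite{And}.

\begin{defin}
The transversal pair {\em has at most one modulus} if for every $n$ its reduction modulo $\gtp^nT_\gtp$ is defined over an algebraically closed field $\Omega_0$ with $k\subseteq\Omega_0\subseteq\ol\kappa$ and ${\rm tr.deg}(\Omega_0/k)\le1$.
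\end{defin}

\subsection{Descent to algebraic Laurent series}
For a uniformizer $t$ of $\kappa$ we put $\kappa_t=\Frac(k[t]^h)$. This is the algebraic closure of $k(t)$ in $\kappa=k((t))$.

\begin{lem}\label{desclem}
Consider a finite pair over $\kappa$. Suppose that its base change to $\ol\kappa$ is defined over a subfield $\Omega_0\supseteq k$ of transcendence degree at most one over $k$. Then there is a uniformizer $t$ of $\kappa$ such that the pair itself is defined over $\kappa_t$.
\end{lem}
\begin{proof}
We use the notation of \S\ref{defsec}. Let $\zeta$ be the point of the pair and put $Z=Z(\zeta)$. Let $L$ be the smallest field of definition of $Z$ that contains $k$. Then $L\subseteq\kappa\cap\Omega_0$.

If $L=k$, let $t$ be any uniformizer. Otherwise choose $w\in L\setminus k$. After inverting $w$ or subtracting a constant from it, we may assume that $w$ has positive order $d$. Then $w=t^d$ for some uniformizer $t$, because $k$ is algebraically closed of characteristic zero. The field $L$ is algebraic over $k(w)$. In both cases $L\subseteq\kappa_t$, so $Z$ comes from a variety $Z_0$ over $\kappa_t$.

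The point $\zeta$ is a smooth point of $Z$. Choose an \'etale map, defined over $\kappa_t$, from a neighborhood of $\zeta$ to an affine space. The field $\kappa_t$ is dense in $\kappa$. By the implicit function theorem, there are points of $Z(\kappa)$ arbitrarily close to $\zeta$ in the $t$-adic topology whose images are $\kappa_t$-rational. These points are algebraic over $\kappa_t$, so they belong to $Z_0(\kappa_t)$.

On the other hand, the orbit map $G_\kappa\to Z$ of $\zeta$ is smooth, since the characteristic is zero. Hence $G(\kappa)\zeta$ is a $t$-adic neighborhood of $\zeta$ in $Z(\kappa)$. It therefore contains a point of $Z_0(\kappa_t)$, and this point gives the required pair over $\kappa_t$.
\end{proof}

\subsection{The criterion}

\begin{theor}\label{curveth}
If the transversal pair at each $\gtp_i$ has at most one modulus, then $(R,\gtb)$ is algebraizable.
\end{theor}
\begin{proof}
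By Theorem \ref{redth} it is enough to algebraize $(S,\gtb S)$, where $S=R/\gta^N$. The ring $S$ is finite over $k[[x]]$, and
$$Q:=S[1/x]=\prod_{i=1}^mQ_i,\qquad Q_i=R_{\gtp_i}/\gtp_i^NR_{\gtp_i}.$$
Let $\kappa_i\subseteq Q_i$ be the coefficient field chosen above. By Lemma \ref{desclem} there are uniformizers $t_i\in\kappa_i$ such that $(Q_i,\gtb Q_i)$ comes from a finite pair $(Q_i^\circ,\gtb_i^\circ)$ over $\Frac(k[t_i]^h)$.

{\it Step 1. A common parameter.} Give $Q$ its topology as a finite-dimensional $k((x))$-vector space. The image of $xS$ in $Q$ is a $k[[x]]$-lattice, so it is open. The element $(t_1,\dots,t_m)$ is topologically nilpotent. Hence, for large $\nu$, the element $(t_1^\nu,\dots,t_m^\nu)$ is the image of some $y\in xS$.

The element $y$ lies in none of the primes $\gtp_i$. So $S$ is finite over $k[[y]]$ and $S[1/y]=Q$. We now have two homomorphisms $k[[y]]\to Q$. One factors through $S$. The other factors through $\prod k[[t_i]]$ and sends $y$ to $(t_i^\nu)_i$. Both are continuous and they agree on $k[y]$, so they are equal.

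{\it Step 2. Gluing.} Put $O=k[y]^h$ and $F=\Frac(O)$. Each $k[t_i]^h$ is finite and free over $O$, and $k[t_i]^h\otimes_Ok[[y]]=k[[t_i]]$. Thus $(Q^\circ,\gtb^\circ)=\prod(Q_i^\circ,\gtb_i^\circ)$ is a finite pair over $F$. By Step 1 its base change to $k((y))$ is $(S[1/y],\gtb S[1/y])$.

By formal gluing \cite[Th. 2.6]{Ar3}, finite $O$-modules are equivalent to triples consisting of a finite $k[[y]]$-module, a finite-dimensional $F$-vector space and an isomorphism between their base changes to $k((y))$. The equivalence is exact and respects tensor products. So there is a finite $O$-algebra $S^\circ$, with an ideal, whose base change to $k[[y]]$ is $(S,\gtb S)$. This algebra and its ideal descend to an \'etale neighborhood of the origin in the $y$-line. The resulting scheme algebraizes $(S,\gtb S)$.
\end{proof}

The following consequence extends Adkins' result \cite{Adk} on weakly normal surfaces in $\bfC^3$ with smooth normalization.

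\begin{cor}
Every reduced seminormal complete noetherian local $k$-algebra of dimension two with residue field $k$ is algebraizable.
\end{cor}
\begin{proof}
By Remark \ref{isorem} we may assume that the singular locus is a curve. Regular morphisms preserve seminormality \cite{GT}, so each $T_\gtp$ is a seminormal curve germ over $\ol\kappa$. Such a germ is the union of the coordinate axes in an affine space \cite{Dav}. It is therefore defined over $k$, and Theorem \ref{curveth} applies with $\gtb$ the unit ideal.
\end{proof}

\section{Log canonical threefolds}\label{lcsec}

\subsection{Moduli of log canonical surface germs}
In this subsection $\Omega$ is an algebraically closed field of characteristic zero. For $j\in\Omega$ we denote by $\Omega_j$ the algebraic closure of $\bfQ(j)$ in $\Omega$. By a {\em surface germ} we mean a normal two-dimensional complete noetherian local $\Omega$-algebra with residue field $\Omega$.

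\subsubsection{The Gorenstein case}

\begin{lem}\label{gorlem}
Let $C$ be a log canonical surface germ with Cartier canonical divisor. Then there is $j\in\Omega$ such that all the algebras $C/\gtm_C^n$ are defined over $\Omega_j$.
\end{lem}
\begin{proof}
By Remark \ref{isorem}, $C$ is the completed local ring of an algebraic surface. This surface descends to a countable algebraically closed subfield of $\Omega$, which can be embedded in $\bfC$. Finite algebras over an algebraically closed field that become isomorphic over an extension field are already isomorphic. So we may assume that $\Omega=\bfC$.

The germ is smooth, Du Val, simple elliptic or a cusp \cite[Ths. 4.20 and 4.21]{KM}. Du Val singularities and cusps are determined by the weighted dual graphs of their minimal good resolutions \cite{Lau}. A simple elliptic singularity is determined by the self-intersection and the $j$-invariant of its exceptional curve \cite{Sai}. Let $j$ be this invariant in the simple elliptic case, and let $j=0$ otherwise.

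It follows that $C/\gtm_C^n$ is isomorphic to each of its conjugates under $\Aut(\bfC/\bfQ(j))$. Its orbit closure is then stable under this group, so it is defined over $\bfQ(j)$. The lemma follows from \S\ref{defsec}.
\end{proof}

\subsubsection{Automorphisms of finite order}
The next lemma is a case of Weil's rigidity theorem \cite{Wei}.

\begin{lem}\label{riglem}
Let $\Omega_0\subseteq\Omega$ be algebraically closed and let $Q$ be a finite $\Omega_0$-algebra. Then every automorphism $h$ of $Q\otimes_{\Omega_0}\Omega$ of finite order is conjugate to one defined over $\Omega_0$.
\end{lem}
\begin{proof}
Let $r$ be the order of $h$. Let $H$ be the algebraic group of automorphisms of $Q$, and let $Y\subseteq H$ be the closed subscheme of elements whose $r$-th power is $1$. The tangent space to $Y_\Omega$ at $h$ is the kernel of $\sum_{i=0}^{r-1}{\rm Ad}(h)^i$ on the Lie algebra. The tangent space to the conjugacy class of $h$ is the image of $1-{\rm Ad}(h)$. In characteristic zero these two spaces coincide. So the conjugacy class is open in $Y_\Omega$, and hence it contains a point of $Y(\Omega_0)$.
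\end{proof}

\subsubsection{The general case}

\begin{prop}\label{surfprop}
Let $T$ be a surface germ and let $\Delta$ be an effective $\bfR$-divisor such that $(\Spec(T),\Delta)$ is log canonical. Let $D$ be a reduced divisor, possibly zero, with $\frac12D\le\Delta$, and let $\gtb$ be its ideal. Then there is $j\in\Omega$ such that for every $n$ the reduction of $(T,\gtb)$ modulo $\gtm_T^n$ is defined over $\Omega_j$.
\end{prop}
\begin{proof}
{\it Step 1. Lowering the boundary.} By Remark \ref{isorem} and \S\ref{divsec}, the germ $T$ and the divisor $\Delta$ come from an algebraic surface. Decreasing the boundary does not decrease the numerical discrepancies, so the pair with boundary $\frac12D$ is numerically log canonical. A numerically log canonical surface pair is log canonical \cite[Prop. 3.5]{Fu1}. Thus $\Theta=K_T+\frac12D$ is $\bfQ$-Cartier and $(\Spec(T),\frac12D)$ is log canonical.

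{\it Step 2. The cyclic cover.} Let $r$ be the least positive integer such that $r\Theta$ is an integral principal divisor. A trivialization of $r\Theta$ defines the $\bfZ/r\bfZ$-graded algebra
$$C=\bigoplus_{i\in\bfZ/r\bfZ}C_i,\qquad C_i=\calO(\lfloor i\Theta\rfloor),\qquad C_0=T.$$
This is the index one cover, see \cite[\S2.3]{Kol}. It is a surface germ, finite over $T$. In codimension one it is ramified exactly over $D$, with index two. The divisor $K_C$ is the pullback of $\Theta$ and is Cartier, and $C$ is log canonical by \cite[Prop. 5.20]{KM}. Let $j$ be the element that Lemma \ref{gorlem} provides for $C$.

We have $\lfloor\Theta\rfloor+\lfloor-\Theta\rfloor=-D$. Therefore the ideal $\gtc=C_1C_{-1}$ of $T$ is contained in $\gtb$ and agrees with $\gtb$ on the punctured spectrum. Hence $\gtb=(\gtc:\gtm_T^a)$ for some $a$.

{\it Step 3. Descending the quotient.} The grading is the eigenspace decomposition of an automorphism of $C$ of order $r$. By Lemmas \ref{gorlem} and \ref{riglem}, the graded algebra $C/\gtm_C^\nu$ is defined over $\Omega_j$ for every $\nu$. Its degree zero part is $T/(T\cap\gtm_C^\nu)$. The image of $\gtc$ in this ring is the product of the parts of degrees $1$ and $-1$. So this finite pair is defined over $\Omega_j$ too.

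Given $n'$, choose $\nu$ with $\gtm_C^\nu\subseteq\gtm_T^{n'}C$. Since $T$ is a direct summand of $C$, we have $T\cap\gtm_C^\nu\subseteq\gtm_T^{n'}$. Consequently, the reduction of $(T,\gtc)$ modulo $\gtm_T^{n'}$ is defined over $\Omega_j$ for every $n'$.

{\it Step 4. Recovering the divisor.} Multiplication by a system of $l$ generators of $\gtm_T^a$ defines a map $T\to(T/\gtc)^l$ with kernel $\gtb$. Given $n$, the Artin--Rees lemma for the image of this map shows that for large $n'$
$$\gtb\subseteq\left((\gtc+\gtm_T^{n'}):\gtm_T^a\right)\subseteq\gtb+\gtm_T^n.$$
So the reduction of $(T,\gtb)$ modulo $\gtm_T^n$ is obtained from the reduction of $(T,\gtc)$ modulo $\gtm_T^{n'}$ by taking a colon ideal and then a quotient by a power of the maximal ideal. Both operations commute with extension of the ground field, and the proposition follows.
\end{proof}

\subsection{The main theorem}

\begin{proof}[Proof of Theorem \ref{mainth}]
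Let $D$ be the reduced support of $\Delta^{\ge1/2}$ and let $\gtb$ be its ideal. By \S\ref{divsec} it suffices to algebraize $(R,\gtb)$. The ring $R$ is normal of dimension three, and $D$ is reduced of dimension two or empty. So their singular loci have dimension at most one. Let $\gta$ be the radical ideal of the union of these loci and the closed point.

If $\gta$ is maximal, we conclude by Remark \ref{isorem}. Otherwise let $\gtp$ be a minimal prime of $\gta$. It has height two, and the pair is log canonical at $\gtp$ by hypothesis. The homomorphism $R_\gtp\to T_\gtp$ is regular. Hence $T_\gtp$ is a surface germ over $\ol\kappa$, the ideal $\gtb T_\gtp$ defines a reduced divisor, and the pullback of $\Delta$ makes $T_\gtp$ a log canonical pair (\S\ref{lcdefsec}).

By Proposition \ref{surfprop}, all finite reductions of $(T_\gtp,\gtb T_\gtp)$ are defined over the algebraic closure of $k(j)$ for some $j\in\ol\kappa$. So each transversal pair has at most one modulus, and Theorem \ref{curveth} applies.
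\end{proof}

\section{Analytic spaces and counterexamples}\label{appsec}

\subsection{Complex analytic threefolds}

\subsubsection{Local algebraicity}

\begin{theor}\label{anth}
Let $X$ be a normal complex space of dimension three, let $x\in X$, and let $\Delta$ be an effective $\bfR$-divisor such that $(X,\Delta)$ is log canonical away from $x$. Then the germ of $(X,\Delta^{\ge1/2})$ at $x$ is biholomorphic to a germ of a complex algebraic pair.
\end{theor}
\begin{proof}
The ring $\calO_{X,x}$ is excellent. A projective log resolution of the pair over $\Spec(\calO_{X,x})$ induces an analytic log resolution near $x$ with the same discrepancies. So the completed pair satisfies the hypothesis of Theorem \ref{mainth}, and it has an algebraization $(X',x')$.

Embed both germs in $(\bfC^e,0)$. Let $I\subseteq K$ be the convergent ideals of $X$ and of the support of $\Delta^{\ge1/2}$, and let $I'\subseteq K'$ be the corresponding ideals for $X'$. Some formal automorphism of $(\bfC^e,0)$ takes the completions of $I',K'$ onto those of $I,K$. In particular, corresponding ideals have the same Hilbert--Samuel functions.

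The conditions $\sigma(I')\subseteq I$ and $\sigma(K')\subseteq K$ can be written as analytic equations for $\sigma$ and auxiliary coefficients. By Artin approximation they are satisfied by a convergent automorphism $\sigma$. The inclusions are equalities because the Hilbert--Samuel functions agree. Finally, we transport the coefficients of $\Delta^{\ge1/2}$ to $X'$, using \S\ref{divsec}.
\end{proof}

\subsubsection{Flips}

\begin{cor}\label{flipcor}
Let $\pi\colon Y\to X$ be a small projective bimeromorphic morphism of normal complex spaces of dimension three. Let $\Delta$ be a $\bfQ$-divisor on $Y$ whose non-zero coefficients are at least $1/2$. Suppose that $(Y,\Delta)$ is log canonical and that $K_Y+\Delta$ or its negative is $\pi$-ample. Then, locally on $X$, the morphism $\pi$ and the divisor $\Delta$ are the analytifications of an algebraic morphism and an algebraic divisor.
\end{cor}
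\begin{proof}
The morphism $\pi$ is an isomorphism outside a discrete subset of $X$. By Theorem \ref{anth} we may therefore assume that $(X,\pi_*\Delta)$ is an open part of an algebraic pair.

Since $\pi$ is small, $\pi_*\calO_Y(r(K_Y+\Delta))=\calO_X(r(K_X+\pi_*\Delta))$ for all sufficiently divisible $r\in\bfZ$. After shrinking $X$, the space $Y$ is the blow up of this rank one sheaf for a sufficiently divisible $r$ of the appropriate sign. The sheaf is algebraic, and blowing up commutes with analytification. The divisor $\Delta$ is the strict transform of $\pi_*\Delta$.
\end{proof}

\subsection{Proof of Theorem \ref{exth}}

\subsubsection{Two independent cross-ratios}
Following Whitney, put
$$\lambda=2+t,\qquad\mu=2+e^t,\qquad q=zw(z+w)(z-\lambda w)(z-\mu w).$$
The five roots $0,\infty,-1,\lambda,\mu$ of the binary form $q$ are distinct at $t=0$. Their cross-ratios generate a subfield of $\kappa=\bfC((t))$ of transcendence degree two over $\bfC$.

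\subsubsection{Hypersurfaces}
For $n\ge4$ let $X_n\subset\bfC^{n+1}$ be the germ at the origin of
$$uv+y_1^2+\dots+y_{n-4}^2=q(z,w,t).$$
Its section $y_1=\dots=y_{n-4}=t=0$ is an isolated compound Du Val point, so it is terminal \cite[\S5.3]{KM}. A complex space is terminal along any Cartier divisor with terminal singularities (Nakayama, see \cite[Th. 1.1]{Fu2}). Hence $X_n$ is terminal.

Let $D\subset\bfC^3$ be the germ $q=0$. Blowing up the $t$-axis gives a log resolution of $(\bfC^3,\frac25D)$, and the exceptional divisor has discrepancy $1-5\cdot\frac25=-1$. So this pair is log canonical. To prove (i) and (ii) it remains to show that neither $X_n$ nor $D$ is algebraizable.

Let $R$ be the completed local ring of either germ. Let $\gtj\subset R$ be its Jacobian ideal, that is, the Fitting ideal of index $\dim(R)$ of the module of continuous differentials. The only minimal prime $\gtp$ of $\gtj$ is the ideal of the $t$-axis. In both cases
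$$(R/\gtj)_\gtp=\kappa[z,w]/(q_z,q_w,q_t).$$
The associated graded algebra of this local ring has degree one part $V=\langle z,w\rangle$. Its relations in degree four form the pencil $U=\langle q_z,q_w\rangle\subset\Sym^4(V)$.

We claim that $U$ determines $q$ up to a scalar. At $t=0$ the derivatives $q_{zz},q_{zw},q_{ww}$ are
$$12z^2w-24zw^2+2w^3,\qquad 4z^3-24z^2w+6zw^2+24w^3,\qquad -8z^3+6z^2w+72zw^2.$$
These are linearly independent, so the three derivatives are also independent over $\kappa$. Suppose that a quintic $p$ satisfies $p_z=\alpha q_z+\beta q_w$ and $p_w=\gamma q_z+\delta q_w$. The identity $p_{zw}=p_{wz}$ forces $\beta=\gamma=0$ and $\alpha=\delta$, and hence $p=\alpha q$. Thus $\kappa q$ is the space of quintics whose first derivatives belong to $U$.

Suppose now that $R=\wh O$, where $O$ is the local ring of a complex algebraic variety at a closed point. Then $\gtj$ is extended from the Jacobian ideal $\gtj_0$ of $O$. The prime $\gtq=\gtp\cap O$ is the generic point of a curve, so its residue field $\kappa_0$ has transcendence degree one over $\bfC$. The homomorphism $O_\gtq\to R_\gtp$ is flat, and $\gtq R_\gtp=\gtp R_\gtp$ because $O$ is excellent. Therefore
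$$\gr\,(R/\gtj)_\gtp=\gr\,(O/\gtj_0)_\gtq\otimes_{\kappa_0}\kappa.$$
So $V$, $U$ and the line $\kappa q$ are defined over $\kappa_0$. The cross-ratios of the roots of $q$ are then algebraic over $\kappa_0$. This contradicts the algebraic independence of $\lambda$ and $\mu$.

\subsubsection{A rational threefold singularity}
Let $\Sigma\subset\bfP^1_{\bfC[[t]]}$ be the sum of the five disjoint sections $0,\infty,-1,\lambda,\mu$. Put
$$A=\bigoplus_{m\ge0}H^0\left(\bfP^1_{\bfC[[t]]},\calO(\lfloor m/2\rfloor\Sigma)\right),$$
and let $R$ be the completion of $A$ at the ideal generated by $t$ and the irrelevant ideal $A_+$.

The groups $H^1$ of the same sheaves vanish, so $A$ is flat over $\bfC[[t]]$ and its formation commutes with base change. By Pinkham's description of graded surface singularities \cite{Pin}, each fiber has a rational singularity. Its minimal resolution consists of a rational $(-5)$-curve and five $(-2)$-curves, which meet it at the points of $\Sigma$. Since $R/tR$ has a rational singularity, $R$ is normal with rational singularities \cite{El2}.

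Suppose that $R=\wh O$ as above, and put $\gtp=A_+R$ and $\gtq=\gtp\cap O$. The prime $\gtq$ is a non-closed singular point of a normal threefold, so its residue field $\kappa_0$ has transcendence degree one over $\bfC$. The homomorphism $O_\gtq\to R_\gtp$ is regular and $\gtq R_\gtp=\gtp R_\gtp$. Hence the minimal resolution of $O_\gtq$ pulls back to the minimal resolution of $R_\gtp$. The central curve and its five marked points are therefore defined over a finite extension of $\kappa_0$. Once again this contradicts the algebraic independence of $\lambda$ and $\mu$, and (iii) is proved. \qed

\end{document}
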